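\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\bf Incidences, Tangencies and Levels of $k$-Intersecting Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of plane curves is \emph{$k$-intersecting} if any two of them have at most $k$ common points. We show that for every $\eps>0$ there is a constant $k$ such that $n$ points and $n$ curves forming a $k$-intersecting family can have $n^{3/2-\eps}$ incidences. This is the first improvement of the lower bound $\Omega(n^{4/3})$ given by straight lines, and it shows that the exponent in the Pach--Sharir theorem has the correct limit as $k\to\infty$.

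We also prove that, for every fixed $k$, a $k$-intersecting family of $n$ x-monotone curves has at most $n^{3/2+o(1)}$ tangencies. The exponents in earlier bounds tended to $2$ with $k$, and $3/2$ is the smallest exponent valid for all $k$. Finally, we show that the maximum complexity of a level among $n$ such curves is $n^{2-\Theta(1/k)}$, by a construction matching an upper bound of Chan.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many extremal theorems about lines in the plane use only the fact that two lines meet at most once. A basic problem is to determine what happens when `once' is replaced by a larger constant. A family of curves is \emph{$k$-intersecting} if any two of its members have at most $k$ common points.

Gir\~ao, Illingworth, Scott and Wood~\cite{GISW} studied this problem for the edges of a drawn multigraph. Suppose that the edges are x-monotone, that no two are homotopic, and that any two cross at most $k$ times. They proved that $m\geq 4n$ edges on $n$ vertices then force $\Omega_k(m^{2+1/k}/n^{1+1/k})$ crossings, and that this is tight. Since the work of Sz\'ekely~\cite{Szekely}, a principal use of such inequalities has been to count incidences. Cutting $n$ curves at $n$ given points produces a drawing with about one edge per incidence and $O_k(n^2)$ crossings. If no two edges are homotopic, then the inequality bounds the number of incidences by
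\begin{equation}\label{eq:PS}
O_k\bigl(n^{(3k+1)/(2k+1)}\bigr)=O_k\bigl(n^{3/2-1/(4k+2)}\bigr).
\end{equation}
In 1998, Pach and Sharir~\cite{PS} proved that \eqref{eq:PS} holds for every $k$-intersecting family.

The tight examples in \cite{GISW} do not give a lower bound for incidences, since their edges would have to be joined into long curves that still meet only $k$ times. For every fixed $k$, the best lower bound has remained the $\Omega(n^{4/3})$ given by lines in a grid, which is optimal for lines by the Szemer\'edi--Trotter theorem~\cite{ST}. Suk and Zhou~\cite{SuZ} describe the gap as a longstanding open problem and ask which of the two bounds is closer to the truth. Our first result answers this for large $k$. Throughout, a \emph{monotone curve} is the graph of a continuous function on an interval.

\begin{theorem}\label{thm:inc}
For every $\eps\in(0,1)$ and every positive integer $C$, there is an integer $k$ such that the following holds for all large $n$. There are $n$ points and a $k$-intersecting family of $n^C$ monotone curves, each of which contains at least $n^{1/2-\eps}$ of the points. In particular, $n$ points and $n$ curves forming a $k$-intersecting family can have $n^{3/2-\eps}$ incidences.
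\end{theorem}

Thus the optimal exponent tends to $3/2$, as does the exponent in \eqref{eq:PS}. For $C=1$ the proof gives $\eps=O(\sqrt{\log\log k/\log k})$. As an explicit instance, $n^{1.34}$ incidences are possible with $k=800$. By comparison, Sharir and Zahl~\cite{SZ} proved that for irreducible algebraic curves of any fixed degree the exponent is less than $7/5$. Theorem~\ref{thm:inc} shows that their bound has no topological analogue.

The second problem concerns tangencies. Two curves in a family are \emph{tangent} if they have exactly one common point, this point is interior to both, the curves do not cross there, and no third curve contains it. Keszegh and P\'alv\"olgyi~\cite{KP} proved that a $k$-intersecting family of $n$ curves has $O_k(n^{2-1/(k+3)})$ tangent pairs. For monotone curves we remove the dependence of the exponent on $k$.

\begin{theorem}\label{thm:tan}
Let $\eps>0$.
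\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $k$, a $k$-intersecting family of $n$ monotone curves has $O_{k,\eps}(n^{3/2+\eps})$ tangent pairs.
\item For some $k$ and all large $n$, there is a $k$-intersecting family of $n$ monotone curves with at least $n^{3/2-\eps}$ tangent pairs.
\end{enumerate}
\end{theorem}

The upper exponent $3/2$ was known in two main settings. For pseudo-parabolas and pseudo-circles, where $k=2$, it is due to Marcus and Tardos~\cite{MT}; a logarithmic factor in their bound was removed by Janzer, Janzer, Methuku and Tardos~\cite{JJMT}. For algebraic curves of bounded degree, Ellenberg, Solymosi and Zahl~\cite{ESZ} obtained it by the polynomial method. Part~(a) recovers their exponent in the real plane with no algebraic assumption, since it extends immediately to curves made of boundedly many monotone pieces. Better bounds hold for monotone curves with $k=1$; see Ackerman and Keszegh~\cite{AK}.

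The third problem is the curved version of the halving line problem. Consider the graphs of $n$ continuous functions on $\mathbb R$, where $n$ is even and no three graphs share a point. A \emph{halving vertex} is a crossing that has exactly $n/2-1$ curves below it. For $k$-intersecting families, Chan~\cite{Chan2} proved that there are $O_k(n^{2-1/(2k)})$ halving vertices, and the same bound holds at every other level. Small improvements appear in \cite{Chan3}. The best published lower bound that we know of, for any fixed $k$, is T\'oth's bound $n e^{\Omega(\sqrt{\log n})}$ for lines~\cite{Toth}. We show that Chan's exponent has the right form.

\begin{theorem}\label{thm:lev}
There is an absolute constant $c$ such that, for every $k\geq 1$ and every even $n$, some $k$-intersecting family of $n$ graphs of continuous functions has $\Omega_k(n^{2-c/k})$ halving vertices.
\end{theorem}

Section~\ref{sec:inc} contains the constructions for Theorems~\ref{thm:inc} and~\ref{thm:tan}(b). Theorem~\ref{thm:tan}(a) is proved in Section~\ref{sec:tan}, and Theorem~\ref{thm:lev} in Section~\ref{sec:lev}. These three sections can be read independently. Section~\ref{sec:open} lists the questions that remain.

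Here is an outline of the ideas. As in \cite{GISW}, we replace monotone curves by sequences, and crossings by alternations. Both constructions build these sequences from the digits of the x-coordinate. For incidences, the slope of a curve at the $j$-th scale is, after normalisation, a polynomial in $j$. The difference of two curves is then monotone at all but boundedly many scales. For tangencies we count $4$-cycles in the graph of tangent pairs, and use the Cauchy--Schwarz inequality to confine them to shorter and shorter intervals. Each step requires sorting the curves by their approximate shape, which is expensive. However, by the Sauer--Shelah lemma, recording the shapes at many scales costs little more than recording them at one. This makes the dependence on $k$ negligible.

\subsection{Notation}

We write $[T]=\{1,\dots,T\}$. An \emph{interval} of integers is a set of consecutive integers. Let $<_1,\dots,<_T$ be linear orders on a set $V$; we call the indices \emph{times}. Two elements \emph{switch} between times $x$ and $x+1$ if $<_x$ and $<_{x+1}$ order them differently. This switch is \emph{inside} an interval $J$ if $x,x+1\in J$.

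A \emph{step} of a real sequence $F$ is a pair $(x,x+1)$ of consecutive indices. It \emph{straddles} a number $c$ if $c$ lies in the closed interval with endpoints $F(x)$ and $F(x+1)$.

\section{Construction of Curves with Many Incidences}\label{sec:inc}

Let $K,B\geq 2$ and $h\geq 1$ be integers, and put $r=B^h$. Write each $x\in\{0,\dots,r-1\}$ in base $B$ as $x=\sum_{j<h}x_jB^j$. For a real polynomial $P$, define
\[
F_P(x)=\sum_{j=0}^{h-1}x_j\,(KB)^j\,P(j).
\]
Note that $F_P$ is linear in $P$. Both constructions rest on the following lemma, in which the bound does not depend on $h$.

\begin{lemma}\label{lem:digits}
Let $P$ be a non-zero real polynomial of degree less than $K$. Then every real number is straddled by at most
\[
\kappa=B^{b}(bB+b+2K)
\]
steps of $F_P$, where $b=4K$. If $K=2$, then we may take $b=2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:inc}]
Consider the $M^K$ polynomials of degree less than $K$ with coefficients in $\{0,\dots,M-1\}$. For each of them, $F_P$ takes integer values in $[0,q)$, where $q=MKh^K(KB)^h$. Our points are those of the grid $\{0,\dots,r-1\}\times\{0,\dots,q-1\}$.

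Choose distinct numbers $\sigma_P\in(0,1/4)$. Over $[x,x+1]$, define the curve of $P$ by
\[
x+t\ \longmapsto\ (1-t)F_P(x)+tF_P(x+1)+\sigma_P\,t(1-t)\qquad(0\leq t\leq 1).
\]
Every curve contains $r$ grid points. For $P\neq P'$, the difference of the two curves is a polynomial of degree exactly two on each unit interval. It has no zero there unless the corresponding step of the integer sequence $F_{P-P'}$ straddles $0$. By Lemma~\ref{lem:digits}, the family is $2\kappa$-intersecting.

Now take $K=\lceil 4C/\eps\rceil$, $B=K^K$ and $M=K^{3Ch}=r^{3C/K}$. Given a large $n$, let $h$ be maximal with $rq\leq n$, and add arbitrary points to reach $n$. Then
\[
n=r^{2+(3C+1)/K+o(1)}\leq r^{2+\eps+o(1)}.
\]
Hence $r\geq n^{1/2-\eps}$, and there are $r^{3C}\geq n^C$ curves. Finally, $k=2\kappa=K^{O(K^2)}$.
\end{proof}

For the explicit instance in the introduction, take $K=2$, $B=5$ and $M=\lceil 5^{h/2}\rceil$, so that $2\kappa=800$. Use all the sequences $F_P+c$ with $c\in\{0,\dots,q-1\}$, each with its own $\sigma$. This gives at least $rq$ curves, each containing $r$ of $2rq$ grid points. Since $rq=(50\sqrt5)^{h+o(h)}$, the resulting exponent is $1+\log 5/\log(50\sqrt5)>1.34$.

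\begin{proof}[Proof of Theorem~\ref{thm:tan}(b)]
Take the grid and the sequences above, with $C=1$ and with $\lfloor n/2\rfloor$ and $\eps/2$ in place of $n$ and $\eps$. Replace each grid point $(x,y)$ by the \emph{cap} $\{(x+t,y-t^2):|t|\leq 1/4\}$. Over the window $[x-1/4,x+1/4]$, let the curve of $P$ be
\[
x+t\ \longmapsto\ F_P(x)+\sigma_P^2-2\sigma_Pt,
\]
and join consecutive windows by segments. In each window this curve is tangent to one cap, at $t=\sigma_P$, and it misses the other caps. No third curve contains the point of tangency. Two of the polygonal curves meet at most once in each window and at most once between consecutive windows. Each meeting lies over a step of $F_{P-P'}$ that straddles $0$. So the family is $3\kappa$-intersecting, and it has $\lfloor n/2\rfloor r\geq n^{3/2-\eps}$ tangent pairs. Add disjoint curves to reach $n$.
\end{proof}

To prove Lemma~\ref{lem:digits} we need to know that a polynomial changes slowly near most integers. The argument is the standard one behind Cartan's lemma on the minimum modulus of a polynomial.

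\begin{lemma}\label{lem:cartan}
Let $P$ and $b$ be as in Lemma~\ref{lem:digits}. For all but at most $b$ integers $j$, we have $P(j)\neq0$ and $|P(j-s)|\leq K^s|P(j)|$ for every integer $s\geq 1$.
\end{lemma}

\begin{proof}
Count the complex roots of $P$ with multiplicity. Call an integer $j$ \emph{crowded} if, for some integer $t\geq 1$, the interval $(j-t,j+t)$ contains the real parts of at least $t$ roots. Choose a minimal family of such intervals covering the crowded integers. No real number lies in three of them, so their values of $t$ sum to less than $2K$. Hence fewer than $4K$ integers are crowded. If $K=2$, then there is at most one root, so at most two integers are crowded.

If $j$ is not crowded, then the roots can be listed as $z_1,z_2,\dots$ with $|j-z_t|\geq t$. Therefore
\[
\frac{|P(j-s)|}{|P(j)|}\leq\prod_{t=1}^{K-1}\Bigl(1+\frac st\Bigr)\leq\prod_{t=1}^{K-1}\Bigl(1+\frac 1t\Bigr)^{s}=K^s.\qedhere
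\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:digits}]
Put $w_j=(KB)^jP(j)$. A \emph{$j$-block} is an interval of $B^j$ indices that agree in all digits $x_i$ with $i\geq j$. Its \emph{range} is the smallest real interval containing the values of $F_P$ on it. This range has length $R_j=(B-1)\sum_{i<j}|w_i|$. Each $(j+1)$-block consists of $B$ consecutive $j$-blocks, and the range of each is obtained from that of the previous one by adding $w_j$.

Call $j\in\{0,\dots,h-1\}$ \emph{good} if $|w_j|>R_j$, and \emph{bad} otherwise. If $j$ satisfies the conclusion of Lemma~\ref{lem:cartan}, then
\[
R_j\leq (B-1)|w_j|\sum_{s=1}^{j}B^{-s}<|w_j|.
\]
So at most $b$ values of $j$ are bad.

Fix a real number $c$, and call a block \emph{active} if its range contains $c$. If $j$ is good, then a $(j+1)$-block contains at most one active $j$-block. Hence, for every $j$, there are at most $B^b$ active $j$-blocks.

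The \emph{scale} of a step $(x,x+1)$ is the largest $j$ for which the $j$-th digits of $x$ and $x+1$ differ. A step of scale $j$ that straddles $c$ lies in an active $(j+1)$-block. So the bad scales account for at most $B^b\,b(B-1)$ such steps.

Since $P$ changes sign fewer than $K$ times, the good scales can be split into at most $b+K$ intervals on each of which $w_j$ has constant sign. Let $\{j_1,\dots,j_2\}$ be one of them, and consider an active $(j_2+1)$-block. The ranges of the $j_1$-blocks inside it are pairwise disjoint and appear in monotone order. Indeed, any two of them are ordered according to the highest digit in which they differ. The steps with scale in $\{j_1,\dots,j_2\}$ are those joining consecutive $j_1$-blocks, so at most two of them in this block straddle $c$. Thus the good scales account for at most $2B^b(b+K)$ steps, and the lemma follows.
\end{proof}

\section{Number of Tangencies}\label{sec:tan}

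We deduce Theorem~\ref{thm:tan}(a) from a statement about linear orders.

\begin{lemma}\label{lem:orders}
Let $V$ be a set of $n$ vertices, each red or blue. Let $<_1,\dots,<_T$ be linear orders on $V$ in which every pair switches at most $k$ times, where $k\geq1$. Let $G$ be a simple graph on $V$ with edges $e_1,\dots,e_T$. Suppose that each $e_x$ joins a red vertex $f$ to a blue vertex $g$, where $g$ is below $f$ in every order and immediately below $f$ in $<_x$. Then $T=O_{k,\eps}(n^{3/2+\eps})$ for every $\eps>0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tan}(a)]
By a random choice, colour the curves so that in at least a quarter of the tangent pairs the upper curve is red and the lower one is blue. These pairs form $G$. List them by the x-coordinates of their points of tangency. Outside their domains, give the red curves the value $+\infty$ and the blue curves the value $-\infty$. At each listed coordinate, order the curves by value, breaking ties by a fixed order in which blue precedes red. The relative order of two curves changes at most twice at each of their common points and endpoints. So Lemma~\ref{lem:orders} applies with $2k+8$ in place of $k$.
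\end{proof}

We use two standard tools. The first is a form of the Sauer--Shelah lemma~\cite{Sauer,Shelah}, which says that a family of subsets of an $N$-set that shatters no set of size $d+1$ has at most $(N+1)^d$ members. Closely related bounds for curves appear in \cite{BHP,GISW}.

\begin{lemma}\label{lem:sauer}
Let $\mathcal A\subseteq\{0,\dots,q\}^p$. Suppose that no $a,a'\in\mathcal A$ have $k+2$ indices, in increasing order, at which $a_i-a'_i$ is alternately positive and negative. Then $|\mathcal A|\leq(pq+1)^{k+1}$.
\end{lemma}

\begin{proof}
Encode $a$ by the set $\{(i,y)\in[p]\times[q]:y\leq a_i\}$. A shattered set has at most one element for each $i$. If it had $k+2$ elements, then its two alternating subsets would give a forbidden pair.
\end{proof}

\begin{lemma}\label{lem:regular}
Consider $p$ partitions of a non-empty finite set $E$, and let $\ell=1+\log_2|E|$. There is a subset $E'$ with $|E'|\geq |E|/(2\ell^p)$ such that, for each partition, the non-empty intersections of its classes with $E'$ have sizes within a factor $4p\ell^p$ of each other.
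\end{lemma}

\begin{proof}
By the pigeonhole principle, there are a set $E_1$ with $|E_1|\geq|E|/\ell^p$ and numbers $z_1,\dots,z_p$ such that each class of the $i$-th partition that meets $E_1$ has size in $[z_i,2z_i)$. There are at most $|E|/z_i$ such classes. While one of them has a positive number of remaining elements smaller than $z_i/(2p\ell^p)$, delete those elements from $E_1$. At most $|E|/(2\ell^p)$ elements are deleted in total.
\end{proof}

For the rest of the section, assume the hypotheses of Lemma~\ref{lem:orders}. An edge $e_x$ \emph{lies in} an interval $J$ if $x\in J$. Suppose that $e_x=vu$ and that $vu'$ is another edge. Then $u$ is between $v$ and $u'$ in $<_x$. Applying this to both edges gives:
\begin{equation}\label{eq:switch}
\text{if distinct edges $vu$ and $vu'$ lie in $J$, then $u$ and $u'$ switch inside $J$.}
\end{equation}

Fix $\alpha>0$ with $1/\alpha$ an integer, and set
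\[
s=100k^2/\alpha^2,\qquad t=s^2,\qquad B=\lceil n^{2/t}\rceil,\qquad \Lambda=B^{3k/\alpha},\qquad L=\Lambda^{32k}.
\]
Thus $s$ and $t$ are constants, while $B$, $\Lambda$ and $L$ are small powers of $n$, and
\begin{equation}\label{eq:small}
(LB)^s\leq B^{97k^2s/\alpha}=O(n^{2\alpha}).
\end{equation}
We assume that $n$ is large in terms of $k$ and $\alpha$. Since $T\leq B^t$, there are partitions $\mathcal J_0,\dots,\mathcal J_t$ of $[T]$ into intervals such that $\mathcal J_0=\{[T]\}$, each interval of $\mathcal J_l$ is the union of at most $B$ intervals of $\mathcal J_{l+1}$, called its \emph{children}, and $\mathcal J_t$ consists of singletons. Intervals from different partitions are regarded as distinct objects.

The next lemma gives every vertex a \emph{type} on every interval. The type of a neighbour of $v$ predicts where it touches $v$, and yet few combinations of types occur along a chain of intervals.

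\begin{lemma}\label{lem:types}
There are a subgraph $G'$ of $G$ with at least $(32k^2)^{-t}n^{-\alpha}T$ edges, and a function $\tau_J$ on $V$ for each $J\in\mathcal J_0\cup\dots\cup\mathcal J_{t-1}$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If edges $vu$ and $vu'$ of $G'$ lie in $J$ and $\tau_J(u)=\tau_J(u')$, then they lie in the same child of $J$.
\item Let $v\in V$, and let $J_0\supseteq\dots\supseteq J_j$ with $J_l\in\mathcal J_l$. As $vu$ ranges over the edges of $G'$ at $v$ that lie in $J_j$, the tuple $(\tau_{J_0}(u),\dots,\tau_{J_{j-1}}(u))$ takes at most $L$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
For a graph $H$ on $V$, let $\Phi(H)$ be the maximum, over all partitions of $V$, of
\[
\sum_{P}e_H(P)\,|P|^{-\alpha},
\]
where $P$ runs over the parts and $e_H(P)$ counts the edges within $P$. The parts of an optimal partition are expanders, in a similar way to Tomon's $\alpha$-maximal graphs~\cite{Tomon}.

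We construct graphs $G=G_0\supseteq\dots\supseteq G_t=G'$. Write $G_l[J]$ for the graph formed by the edges of $G_l$ lying in $J$, and put $\Phi_l=\sum_{J\in\mathcal J_l}\Phi(G_l[J])$. To obtain $G_{l+1}$, take an optimal partition for each $G_l[J]$ with $J\in\mathcal J_l$, and delete the edges between different parts. Within each part we will define $\tau_J$, and then secure (i) while keeping at least a $1/(32k^2)$ proportion of the edges. Using the same partition for the children of $J$ shows that $\Phi_{l+1}\geq\Phi_l/(32k^2)$. Since $\Phi_0\geq n^{-\alpha}T$ and $|E(G')|\geq\Phi_t$, the graph $G'$ will have enough edges.

So fix $J\in\mathcal J_l$ and a part $P$, and let $H$ be the subgraph of $G_l[J]$ induced by $P$. If $|P|<4\Lambda$, then call $P$ \emph{small}, set $\tau_J(u)=u$ for $u\in P$, and keep every edge. Assume from now on that $|P|\geq4\Lambda$.

\emph{Defining the types.} Let $w=\lfloor|P|/(4\Lambda)\rfloor$, so $|P|/w\leq8\Lambda$. There is a set $S\subseteq P$ of size $O(\Lambda\log n)$ that meets every set of $w$ consecutive elements of $P$ in each of the $T$ orders. Indeed, there are at most $n^3$ such sets, so a random choice works. The \emph{height} of a vertex at time $x$ is the number of elements of $S$ strictly below it in $<_x$. At any time, at most $w$ vertices of $P$ have a given height.

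There are at most $k|S||P|$ switches between an element of $S$ and an element of $P$. Cut the children of $J$ greedily into intervals, called \emph{slabs}, each with at most $w$ of these switches inside it. This gives at most $B+8k\Lambda|S|\leq\Lambda^3$ slabs. For $u\in P$, let $\tau_J(u)$ record $P$ together with the minimum and maximum height of $u$ on each slab.

A \emph{cell} is a pair $(I,a)$, where $I$ is a slab and $0\leq a\leq|S|+1$. There are at most $\Lambda^5$ cells. A vertex $u\in P$ \emph{visits} $(I,a)$ if its minimum height on $I$ is at most $a$ and its maximum height on $I$ is at least $a-1$. This depends only on $\tau_J(u)$. All but at most $2w$ vertices of $P$ have constant height on a given slab. Hence each cell has at most $4w\leq|P|/\Lambda$ visitors.

For an edge $e$ of $H$ and a child $J'$ of $J$, let $C(e,J')$ be the set of cells $(I,a)$ with $I\subseteq J'$ that both ends of $e$ visit. The ends of $e_x$ have heights differing by at most one at time $x$. So $C(e,J')\neq\emptyset$ if $e$ lies in $J'$. Moreover, for edges $vu$ and $vu'$ of $H$:
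\begin{equation}\label{eq:nested}
\text{if $u,u'$ do not switch inside $J'$, then $C(vu,J')$ and $C(vu',J')$ are nested.}
\end{equation}
This is because one of the two vertices, say $u$, stays between $v$ and $u'$ throughout $J'$. It therefore visits every cell over $J'$ that both $v$ and $u'$ visit.

\emph{Making the cells sparse.} Write $e(U)=e_H(U)$ and $\vol(U)=\sum_{v\in U}\deg_H(v)$, and let $\theta=4\Lambda^{-\alpha}=4B^{-3k}$. Choose a maximal family of disjoint sets $U\subseteq P$ satisfying $|U|\leq|P|/\Lambda$ and $e(U)>\theta\vol(U)$. Replacing $P$ by these sets and by singletons cannot improve the partition, so $\sum_U e(U)\leq\Lambda^{-\alpha}e(P)$. Hence $\sum_U\vol(U)\leq e(P)/4$. Deleting all these sets from $H$ leaves a graph $H'$ with at least $3e(P)/4$ edges.

Every non-empty set $U$ of vertices of $H'$ that visit a given cell satisfies $e(U)\leq\theta\vol(U)$. So some $v\in U$ has at most $2\theta\deg_H(v)$ neighbours in $U$. Removing such vertices one at a time, we obtain for each cell an orientation of the subgraph of $H'$ induced by its visitors, in which every vertex $v$ has out-degree at most $2\theta\deg_H(v)$.

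\emph{Locating the edges.} Call an edge $e$ of $H'$ \emph{spread} if $C(e,J')\neq\emptyset$ for at least $4k$ children $J'$. We claim that at most $e(P)/4$ edges are spread.

A spread edge $e$ has an end $v$ and $2k$ children $J'$ such that, for each of them, $C(e,J')$ is non-empty and $e$ is directed away from $v$ in at least half of its cells. The \emph{record} of $e$ consists of $v$, these $2k$ children, and the number $\lfloor\log_2|C(e,J')|\rfloor$ for each of them. There are at most $(6B\log_2\Lambda)^{2k}$ records with a given $v$.

Consider the $\mu$ edges with a given record. The ends other than $v$ of any two of them switch inside at most $k$ of the $2k$ children. So for one of these children $J'$, at least half of the pairs do not switch inside $J'$. By \eqref{eq:nested} and averaging, one of the edges, $e$, satisfies $C(e',J')\subseteq C(e,J')$ for at least $1+(\mu-1)/4\geq\mu/4$ of the edges $e'$. Each such $e'$ is directed away from $v$ in at least $|C(e',J')|/2\geq|C(e,J')|/4$ cells of $C(e,J')$. Summing out-degrees over these cells gives $\mu/16\leq2\theta\deg_H(v)$. The number of spread edges is therefore at most
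\[
\sum_{v\in P}32\theta\deg_H(v)\,(6B\log_2\Lambda)^{2k}=256\,B^{-k}(6\log_2\Lambda)^{2k}\,e(P)\leq e(P)/4,
\]
as claimed.

Delete the spread edges from $H'$, leaving at least $e(P)/2$ edges. The edges $vu$ with a given $v$ and a given value of $\tau_J(u)$ all have the same sets $C(vu,J')$, so they lie in fewer than $4k$ children. For every blue $v$ and every type, keep only the edges in the child containing most of them. Then do the same for every red $v$. At least $e(P)/(32k^2)$ edges remain, and (i) holds for $J$.

\emph{Counting the types.} It remains to check (ii). For $l<j$, let $P_l$ be the part containing $v$ in the partition chosen for $J_l$. Every vertex $u$ under consideration belongs to all the $P_l$. If some $P_l$ is small, then there are fewer than $4\Lambda$ such vertices and we are done.

Otherwise, let $S_l$ be the set $S$ chosen for $P_l$, and let $S^*=\bigcup_l S_l$, so $|S^*|\leq\Lambda^2$. Cut $[T]$ at both ends of every slab used for $P_0,\dots,P_{j-1}$, and at every switch between two elements of $S^*$. This gives at most $2t\Lambda^3+k\Lambda^4+1\leq\Lambda^5$ intervals, which we call \emph{atoms}. The order of $S^*$ is constant on an atom, so there the height with respect to $S_l$ is a non-decreasing function of the height with respect to $S^*$. Hence the whole tuple of types of $u$ is determined by two sequences: the minimum heights and the maximum heights of $u$ with respect to $S^*$ on the atoms.

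If $u$ has a smaller minimum than $u'$ on an atom, then $u$ is below $u'$ at some time in that atom. The same holds for maxima. Since two vertices switch at most $k$ times, Lemma~\ref{lem:sauer} applies to both families of sequences. The number of tuples is at most $(\Lambda^7+1)^{2(k+1)}\leq L$.
\end{proof}

We now count $4$-cycles.

\begin{proof}[Proof of Lemma~\ref{lem:orders}]
Write $X\lesssim Y$ if $X\leq(\log n)^cY$ for some $c$ depending only on $k$ and $\alpha$. We may assume that $T\geq 1$. Let $G'$ be given by Lemma~\ref{lem:types}, and let $J_l(e)$ be the interval of $\mathcal J_l$ in which an edge $e$ lies.

For each colour, each $i\in\{0,s,\dots,t\}$ and each $l$ with $i\leq l\leq t$, partition the edges $e=vu$ of $G'$, where $v$ has the given colour, according to
\begin{equation}\label{eq:partition}
\bigl(v,\ J_l(e),\ \tau_{J_i(e)}(u),\dots,\tau_{J_{l-1}(e)}(u)\bigr).
\end{equation}
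Apply Lemma~\ref{lem:regular} to these boundedly many partitions, and discard all edges outside the resulting set. This leaves $m\gtrsim n^{-\alpha}T$ edges, and (i) and (ii) still hold.

For $i\in\{0,s,\dots,t\}$, let $r_i$ and $b_i$ be the maximum number of edges in one interval of $\mathcal J_i$ at a red vertex and at a blue vertex, respectively. Put $d_i=\max\{r_i,b_i\}$. For a labelling $\lambda$ of the edges, let $Q(\lambda)$ be the number of quadruples $(f,f',g,g')$, with $f,f'$ red and $g,g'$ blue, such that $fg,fg',f'g,f'g'$ are edges with the same label. We allow $f=f'$ and $g=g'$. Let $Q_i$ be this number for the labelling $e\mapsto J_i(e)$.

Fix $i\in\{0,s,\dots,t-s\}$ and let $j=i+s$. We claim that
\begin{equation}\label{eq:step}
Q_i\lesssim L\,\frac{b_i}{b_j}\,(Q_j+md_i).
\end{equation}
For an edge $e$ with red end $f$, define the labels
\[
\lambda_l(e)=\bigl(J_l(e),\tau_{J_i(e)}(f),\dots,\tau_{J_{l-1}(e)}(f)\bigr),\qquad
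\lambda_l^+(e)=\bigl(\lambda_l(e),\tau_{J_l(e)}(f)\bigr),
\]
the first for $i\leq l\leq j$ and the second for $i\leq l<j$. Let $z_l$ be the maximum number of edges at a blue vertex with the same value of $\lambda_l$. Then $z_i=b_i$, and $b_j\leq Lz_j$ by (ii).

Since the classes of each partition \eqref{eq:partition} have nearly equal sizes, the edges at a blue vertex with a given value of $\lambda_l$ take $\lesssim z_l/z_{l+1}$ values of $\lambda_{l+1}$. They take no more values of $\lambda_l^+$. Now $Q(\lambda_l)$ is the sum, over all labels and all pairs $(g,g')$, of the square of the number of red vertices joined to both $g$ and $g'$ by edges with that label. Split these red vertices according to their type on the interval named in the label. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:A}
Q(\lambda_l)\lesssim\frac{z_l}{z_{l+1}}\,Q(\lambda_l^+).
\end{equation}

Next write $Q(\lambda_l^+)$ as a sum of squares in the other way, over all labels and all pairs $(f,f')$. The terms with $f=f'$ contribute at most $md_i$. Suppose that $f\neq f'$, and that $fg$ and $f'g$ have the same value of $\lambda_l^+$, which names the interval $J$. By (i), these two edges lie in the same child of $J$. By \eqref{eq:switch}, the vertices $f$ and $f'$ switch inside that child. So, for a fixed label and a fixed pair $(f,f')$, the vertices $g$ fall into at most $k$ groups according to the child. Two vertices from the same group form, with $f$ and $f'$, a quadruple counted by $Q(\lambda_{l+1})$. By the Cauchy--Schwarz inequality again,
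\begin{equation}\label{eq:B}
Q(\lambda_l^+)\leq k\,Q(\lambda_{l+1})+md_i.
\end{equation}
Apply \eqref{eq:A} and \eqref{eq:B} for $l=i,\dots,j-1$. The ratios $z_l/z_{l+1}$ are at least $1$, and their product is at most $Lb_i/b_j$. Since $Q(\lambda_i)=Q_i$ and $Q(\lambda_j)\leq Q_j$, this proves \eqref{eq:step}.

By symmetry, \eqref{eq:step} also holds with $r_i/r_j$ in place of $b_i/b_j$. For the colour that attains $d_j$, this ratio is at most $d_i/d_j$. Also $d_i\leq B^sd_j$. Therefore
\[
\frac{Q_i}{d_i}\lesssim L\Bigl(\frac{Q_j}{d_j}+B^sm\Bigr).
\]
We have $Q_t=m$ and $d_t=1$. Applying this inequality $s$ times and using \eqref{eq:small}, we obtain
\[
Q_0/d_0\lesssim(LB)^sm\lesssim n^{2\alpha}m.
\]

Finally, let $n_{\mathrm r}$ and $n_{\mathrm b}$ be the numbers of non-isolated red and blue vertices. The partitions \eqref{eq:partition} with $i=l=0$ show that $n_{\mathrm r}\lesssim m/r_0$ and $n_{\mathrm b}\lesssim m/b_0$. Two applications of the Cauchy--Schwarz inequality give
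\[
Q_0\geq\frac{m^4}{n_{\mathrm r}^2n_{\mathrm b}^2}\gtrsim r_0^2b_0^2\geq d_0\Bigl(\frac mn\Bigr)^3,
\]
where the last step uses $r_0,b_0\geq m/n$. Hence $m^2\lesssim n^{3+2\alpha}$, and so $T\lesssim n^{3/2+2\alpha}$. Since $\alpha$ can be arbitrarily small, the lemma follows.
\end{proof}

\section{Construction of Curves with a Large Level}\label{sec:lev}

To prove Theorem~\ref{thm:lev} we first prescribe which curves are in the lower half at each time. Let $A_1,\dots,A_T$ be subsets of a set $V$. For $u,u'\in V$, delete the zeros from the sequence $(\mathbf 1_{A_x}(u)-\mathbf 1_{A_x}(u'))_{x\in[T]}$. The number of sign changes in what remains is the \emph{alternation} of $u$ and $u'$. This is the number of crossings of two sign sequences in the sense of \cite{GISW}.

\begin{lemma}\label{lem:realise}
Let $A_1,\dots,A_T$ be distinct subsets of size $n/2$ of an $n$-set, such that every pair of elements has alternation at most $k-1$. Then some $k$-intersecting family of $n$ graphs of continuous functions has at least $T-1$ halving vertices.
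\end{lemma}

\begin{proof}
Define $<_x$ lexicographically by membership of $A_x,A_{x-1},\dots,A_1$, with members placed first and ties broken by a fixed order. Then $A_x$ is the lower half of $<_x$. A pair can switch only at the first non-zero term of its sequence or at a sign change, so it switches at most $k$ times. Pass from each order to the next by adjacent transpositions, using only the pairs that switch, once each. Draw the result as a wiring diagram. The lower half changes only at halving vertices, and it changes at least $T-1$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lev}]
Let $s,h\geq1$, and put $B=2^s$, $\sigma=32B$ and $\rho=32\sigma$. The times are the $B^{2h}$ tuples $p=(\xi_j,\eta_j)_{0\leq j<h}$ with entries in $\{0,\dots,B-1\}$. We list them in Morton's Z-order. That is, write $\xi_{h-1}\dots\xi_0$ and $\eta_{h-1}\dots\eta_0$ as binary strings of length $sh$, interleave the two strings, and order the results lexicographically.

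For $0\leq j<h$, let
\[
X_j=\sum_{i>j}\sigma^i\xi_i,\qquad Y_j=\sum_{i>j}\rho^i\eta_i,\qquad \delta_j=\frac32\sum_{0\leq i<j}64^{\,i-j}<\frac1{32}.
\]
Define two linear forms of \emph{rank} $j$, each of \emph{weight} $2^j$, by
\[
\beta_j^{\pm}=Y_j-a_j^{\pm}X_j+\rho^j\bigl((\delta_j\pm1)\xi_j-\eta_j\bigr),
\]
where $a_j^-=32^j$ and $a_j^+=2\cdot32^j$ are their \emph{slopes}. Add one more form $\beta_*=\sum_i\rho^i\eta_i$, of rank $-1$, weight $2$ and slope $0$. All coefficients are integers, and the total weight is $2^{h+1}$.

The weighted sum of the forms is zero. Indeed, in this sum the coefficients of $\eta_j$ and $\xi_j$ are
\[
\rho^j\Bigl(2+\sum_{i<j}2^{i+1}-2^{j+1}\Bigr)=0\qquad\text{and}\qquad 2^{j+1}\rho^j\delta_j-3\sigma^j\sum_{i<j}64^i=0.
\]
In each form, the coefficients of $\xi_i$ and $\eta_i$ have absolute value at most $2\rho^i$ and $\rho^i$, respectively. So the terms with $i\leq j$ contribute at most $E_j=4B\rho^j$ in absolute value. In particular, every form takes values in $[-\rho^h,\rho^h]$.

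For each form $\beta$ and each integer $b\in(-\rho^h,\rho^h]$, let $V$ contain as many copies of $(\beta,b)$ as the weight of $\beta$. Then $|V|=4(2\rho)^h$. Let $A_p$ consist of the elements $(\beta,b)$ with $\beta(p)\geq b$. Since the weighted sum of the forms is zero, $|A_p|=|V|/2$. The set $A_p$ determines the value of every form at $p$. The value of $\beta_*$ determines all the $\eta_j$, and the values $\beta_j^+-\beta_j^-=2\rho^j\xi_j-32^jX_j$ determine the $\xi_j$ in decreasing order of $j$. So the sets $A_p$ are distinct.

We claim that any two elements $(\beta,b)$ and $(\beta',b')$ have alternation $O(s)$, with an absolute implied constant. If $\beta=\beta'$, then the alternation is zero. Otherwise, suppose that their slopes satisfy $a>a'$, and let $j\geq 0$ be the rank of $\beta$. Then $\beta'$ has rank at most $j$, and $a-a'\geq32^j/2$. Let
\[
D^+=\{p:\beta(p)\geq b,\ \beta'(p)<b'\},\qquad D^-=\{p:\beta(p)<b,\ \beta'(p)\geq b'\}.
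\]
It suffices to split the times into $O(s)$ intervals, none of which meets both $D^+$ and $D^-$.

Take $p\in D^+$ and $p'\in D^-$, and let $\Delta X=X_j(p')-X_j(p)$ and $\Delta Y=Y_j(p')-Y_j(p)$. Since $\beta(p')<\beta(p)$ and $\beta'(p')>\beta'(p)$,
\[
a'\Delta X-2E_j<\Delta Y<a\Delta X+2E_j.
\]
Thus $(a-a')\Delta X>-4E_j$. But $\Delta X$ is a multiple of $\sigma^{j+1}$ and $(a-a')\sigma^{j+1}\geq4E_j$, so $\Delta X\geq0$. Then $\Delta Y>-2E_j$, and $\Delta Y$ is a multiple of $\rho^{j+1}>2E_j$, so $\Delta Y\geq0$.

Group the times into intervals according to their entries with index greater than $j$. Z-order extends the coordinatewise order, so the group of $p$ is no later than the group of $p'$. Hence there is a group $\Gamma$ such that no time before $\Gamma$ is in $D^-$ and no time after $\Gamma$ is in $D^+$.

On $\Gamma$, up to additive constants,
\[
\beta/\rho^j=\ell(\xi_j,\eta_j)\qquad\text{and}\qquad\beta'/\rho^j=\ell'(\xi_j,\eta_j)+\zeta,\quad|\zeta|\leq1,
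\]
where $\ell(\xi,\eta)=(\delta_j\pm1)\xi-\eta$. The form $\ell'$ is $(\delta_j\mp1)\xi-\eta$ if $\beta'$ has rank $j$, and otherwise it is $\eta-\delta'\xi$ with $0\leq\delta'\leq1/16$. In both cases, the coefficients of $\ell$ and $\ell'$ have absolute value at most $2$, and their determinant has absolute value at least $1/2$.

Each dyadic subsquare of $\{0,\dots,B-1\}^2$, viewed as a set of values of $(\xi_j,\eta_j)$, corresponds to an interval of times in $\Gamma$. Call the square \emph{mixed} if this interval meets both $D^+$ and $D^-$. On a mixed square of side $2^u$, both $\beta$ and $\beta'$ take values on each side of their thresholds. So $\ell$ and $\ell'$ are within $O(2^u)$ of two fixed numbers throughout the square. By the determinant bound, there are $O(1)$ mixed squares of each side length. No square of side $1$ is mixed, since $\beta$ is constant on it. Repeatedly splitting the mixed squares into four therefore divides $\Gamma$ into $O(s)$ suitable intervals. This proves the claim.

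By Lemma~\ref{lem:realise}, there is an $O(s)$-intersecting family of $N=4\cdot2^{(s+11)h}$ curves with at least
\[
2^{2sh}-1=(N/4)^{2-22/(s+11)}-1
\]
halving vertices. Given a sufficiently large $k$, take $s$ as large as the bound on intersections allows, so $s=\Omega(k)$. Given a large even $n$, take $h$ maximal with $N\leq n$, and add equally many horizontal lines above and below the family. For bounded $k$ the theorem is trivial once $c$ is large enough.
\end{proof}

\section{Open Problems}\label{sec:open}

Let $\gamma_k$ be the infimum of the numbers $\gamma$ such that $n$ points and a $k$-intersecting family of $n$ curves always have $O(n^\gamma)$ incidences. By Theorem~\ref{thm:inc} and \eqref{eq:PS},
\[
\frac1{4k+2}\leq\frac32-\gamma_k\leq O\Bigl(\sqrt{\frac{\log\log k}{\log k}}\Bigr).
\]
We have determined the limit of $\gamma_k$, but not its value for any fixed $k\geq2$. Does $3/2-\gamma_k$ decay polynomially in $k$? What is the least $k$ with $\gamma_k>4/3$? It is at most $800$, and the case $k=2$ is of particular interest because it includes pseudo-circles.

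The proof of Theorem~\ref{thm:tan}(a) uses monotonicity to place all the tangencies in a single order. Does the bound $n^{3/2+o(1)}$ hold for arbitrary $k$-intersecting curves? Even for $k=1$, the current bound in that generality is $O(n^{5/3})$~\cite{AK}.

\begin{thebibliography}{99}
\small
\bibitem{AK} E.~Ackerman and B.~Keszegh. On the maximum number of tangencies among $1$-intersecting curves. arXiv:2603.11885, 2026.
\bibitem{BHP} S.~Buzaglo, R.~Holzman and R.~Pinchasi. On $s$-intersecting curves and related problems. In \emph{Proc.\ 24th Symposium on Computational Geometry}, 2008.
\bibitem{Chan2} T.~M.~Chan. On levels in arrangements of curves, II: a simple inequality and its consequences. \emph{Discrete Comput.\ Geom.} 34, 2005.
\bibitem{Chan3} T.~M.~Chan. On levels in arrangements of curves, III: further improvements. In \emph{Proc.\ 24th Symposium on Computational Geometry}, 2008.
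\bibitem{ESZ} J.~S.~Ellenberg, J.~Solymosi and J.~Zahl. New bounds on curve tangencies and orthogonalities. \emph{Discrete Anal.}, 2016.
\bibitem{GISW} A.~Gir\~ao, F.~Illingworth, A.~Scott and D.~R.~Wood. Non-homotopic drawings of multigraphs. arXiv:2401.10615, 2024.
\bibitem{JJMT} B.~Janzer, O.~Janzer, A.~Methuku and G.~Tardos. Tight bounds for intersection-reverse sequences, edge-ordered graphs, and applications. \emph{J.\ London Math.\ Soc.} 112, 2025.
\bibitem{KP} B.~Keszegh and D.~P\'alv\"olgyi. The number of tangencies between two families of curves. \emph{Combinatorica} 43, 2023.
\bibitem{MT} A.~Marcus and G.~Tardos. Intersection reverse sequences and geometric applications. \emph{J.\ Combin.\ Theory Ser.~A} 113, 2006.
\bibitem{PS} J.~Pach and M.~Sharir. On the number of incidences between points and curves. \emph{Combin.\ Probab.\ Comput.} 7, 1998.
\bibitem{Sauer} N.~Sauer. On the density of families of sets. \emph{J.\ Combin.\ Theory Ser.~A} 13, 1972.
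\bibitem{SZ} M.~Sharir and J.~Zahl. Cutting algebraic curves into pseudo-segments and applications. \emph{J.\ Combin.\ Theory Ser.~A} 150, 2017.
\bibitem{Shelah} S.~Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. \emph{Pacific J.\ Math.} 41, 1972.
\bibitem{SuZ} A.~Suk and S.~Zhou. Extremal structure in dense arrangements of $k$-intersecting curves. arXiv:2605.20705, 2026.
\bibitem{Szekely} L.~A.~Sz\'ekely. Crossing numbers and hard Erd\H{o}s problems in discrete geometry. \emph{Combin.\ Probab.\ Comput.} 6, 1997.
\bibitem{ST} E.~Szemer\'edi and W.~T.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3, 1983.
\bibitem{Tomon} I.~Tomon. Robust (rainbow) subdivisions and simplicial cycles. \emph{Adv.\ Comb.}, 2024.
\bibitem{Toth} G.~T\'oth. Point sets with many $k$-sets. \emph{Discrete Comput.\ Geom.} 26, 2001.
\end{thebibliography}

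\end{document}
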